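\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\curl}{\mathop{\rm curl}\nolimits}
\renewcommand{\div}{\mathop{\rm div}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cV}{{\cal V}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Bigl\langle #1\Bigr\rangle}
\newcommand{\proof}{{\noindent\bf Proof:\ }}
\newcommand{\QED}{\mbox{}\hfill$\Box$\medskip}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

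\begin{document}

\title{Global Three-Dimensional Stability of Burgers Vortices\\
at Low Reynolds Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the axisymmetric Burgers vortex attracts three-dimensional
perturbations of arbitrary size, provided its circulation Reynolds number
is below an absolute constant. The perturbation is only required to have
finite energy, either in the whole space or per axial period. Every
suitable weak solution then becomes smooth and converges to the vortex,
uniformly and with all derivatives, around almost every horizontal plane
carried by the strain. The kinetic energy of the perturbation cannot serve
as a Lyapunov functional at any nonzero Reynolds number. We replace it with
a functional in which the vortex is recentered independently at each length
scale and at each height.
\end{abstract}

\section{Introduction}\label{intro}

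The vortex found by Burgers \cite{Bu} is the simplest exact flow in which
stretching compensates the viscous spreading of vorticity, and it is the
standard model for the intense tubes seen in turbulence \cite{To,MKO}.
These tubes emerge from, and live in, a strongly disordered flow. To
justify the model one would therefore like to know that a strained flow
with nonzero circulation {\em organizes itself} into a Burgers vortex, and
not only that the vortex survives small disturbances.

For two-dimensional perturbations this is known. Gallay and Wayne
\cite{GW1} proved that the vortex attracts all integrable vorticity
distributions with the same circulation. Their proof relies on the scalar
character of the two-dimensional vorticity equation.

In three dimensions the question of global stability was raised in 1981
by Leibovich and Holmes \cite{LH}, who found that the energy method does
not settle it for any Reynolds number, however small. Subsequent work has
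dealt with the linearized equation \cite{RD,SR} and with small
perturbations. Local stability was established by Gallay and Wayne
\cite{GW2} at low Reynolds numbers, and by Gallay and Maekawa \cite{GM1}
at all Reynolds numbers; see also \cite{MMP} for time-dependent strains
and \cite{GM3} for a survey. To our knowledge, no published result covers
large three-dimensional perturbations.

Large perturbations have been treated for related flows without strain:
small singular solutions obeying a Hardy-type inequality \cite{KPS}, Oseen
vortices of small circulation in planar exterior domains \cite{GM2}, and
Oseen vortices with helical perturbations \cite{Vi}. In those problems
viscosity eventually makes the perturbation small or two-dimensional.
Here the strain keeps supplying energy, whose total amount may grow
exponentially, and it lengthens any axial period exponentially, so that no
uniform Poincar\'e inequality is available. The purpose of this paper is
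to prove a global stability theorem in spite of these obstacles, when the
Reynolds number is small.

\medskip
We choose units in which the viscosity, the density and the axial strain
rate are equal to one, so that the Navier-Stokes equations read
\begin{equation}\label{NS}
 \partial_t u+(u\cdot\nabla)u=\Delta u-\nabla P,\qquad \div u=0 .
\end{equation}
We write $x=(x_h,x_3)\in\R^2\times\R$, $x_h^\perp=(-x_2,x_1)$ and
$\nabla^\perp=(-\partial_2,\partial_1)$. Let
$G_\theta(x_h)=(4\pi\theta)^{-1}e^{-|x_h|^2/4\theta}$ and $G=G_1$. The
planar velocity field with vorticity $G$ is
\begin{equation}\label{Wdef}
 W(x_h)=\frac{x_h^\perp}{2\pi|x_h|^2}\bigl(1-e^{-|x_h|^2/4}\bigr)
 =-\int_1^\infty\nabla^\perp G_\theta(x_h)\dd\theta .
\end{equation}
The {\em Burgers vortex} is the stationary solution
\[
 u^B=Mx+\alpha W,\qquad M={\rm diag}\bigl(-\tfrac12,-\tfrac12,1\bigr),
\]
with pressure $-\frac12|Mx|^2+\alpha^2p^W(x_h)$, where $p^W$ is smooth and
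bounded. The number $|\alpha|$ is the circulation divided by the
viscosity, that is, the Reynolds number. If $u=u^B+v$, then
\begin{equation}\label{veq}
 \partial_tv+(u^B\cdot\nabla)v+(v\cdot\nabla)u^B+(v\cdot\nabla)v
 =\Delta v-\nabla p,\qquad\div v=0,
\end{equation}
and the pressure of the perturbation is given by
\begin{equation}\label{press}
 \nabla p=-\nabla\Delta^{-1}\bigl(3\partial_3v_3+\partial_i\partial_j
 T_{ij}\bigr),\qquad T=v\otimes v+\alpha W\otimes v+\alpha v\otimes W,
\end{equation}
where $\Delta^{-1}$ is the convolution with the fundamental solution in
$\R^3$.

The strain carries the plane $x_3=a$ to the plane $x_3=ae^t$. We call $a$
the {\em label} of that plane. We treat two situations at once. For {\em
localized} perturbations the set of labels is $I=\R$. For {\em periodic}
perturbations it is $I=\R/\ell\Z$, with $\ell>0$ arbitrary, and
$v(\cdot,t)$ has period $\ell e^t$ in $x_3$. In both cases, if $\Phi$ is a
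function of $x_3$ and $v$ a function of $x$, we set at time $t$
\[
 \av{\Phi}=\int_I\Phi(ae^t)\dd a,\qquad \|v\|^2=\av{|v|_2^2}.
\]
Here and below $|\cdot|_p$ is the norm of $L^p(\R^2)$ in the horizontal
variables. Thus $\|v\|^2$ is $e^{-t}$ times the squared $L^2$ norm of $v$
on $\R^3$, or on one period.

\begin{definition}\label{suit}
Let $v_0$ be divergence-free with $\|v_0\|<\infty$. A {\em suitable weak
solution} with initial data $v_0$ is a distributional solution of
\eqref{veq}, \eqref{press} for $t>0$ such that:\\[1mm]
i) $\|v\|\in L^\infty(0,T)$ and $\|\nabla v\|\in L^2(0,T)$ for all $T>0$,
the map $t\mapsto v(t)$ is weakly continuous in $L^2_{\rm loc}$, and
$v(0)=v_0$;\\[1mm]
ii) $u=u^B+v$ satisfies the local energy inequality of \cite{CKN};\\[1mm]
iii) for all $t>0$, with
$\Pi(v)=\av{\int_{\R^2}(v_h\otimes v_h):\nabla W\dd x_h}$,
\begin{equation}\label{energy}
 \frac12\|v(t)\|^2+\int_0^t\Bigl(\|\nabla v\|^2+\frac32\|v_3\|^2
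 +\alpha\Pi(v)\Bigr)\dd s\le\frac12\|v_0\|^2 .
\end{equation}
\end{definition}

Such solutions exist for all $v_0$, by the classical construction recalled
in Section~\ref{exist}. Our main result applies to all of them.

\begin{theorem}\label{main}
There is an absolute constant $\alpha_*>0$ with the following property.
Let $|\alpha|\le\alpha_*$, let $v_0$ be any localized or periodic
divergence-free field with $\|v_0\|<\infty$, and let $v$ be a suitable
weak solution with initial data $v_0$. Then, for almost every $a\in I$ and
every $L>0$, the field $v(\cdot,t)$ is smooth in the slab
$|x_3-ae^t|\le L$ for all sufficiently large $t$, and
\begin{equation}\label{conv}
 \lim_{t\to\infty}\ \sup_{x_h\in\R^2}\ \sup_{|x_3-ae^t|\le L}
 |\nabla^kv(x,t)|=0\qquad\hbox{for all }k\ge0 .
\end{equation}
\end{theorem}

No label is distinguished. Indeed, if $v$ is a solution, so is
$v^a(x,t)=v(x_h,x_3+ae^t,t)$, and its initial data are a vertical
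translate of $v_0$. The theorem can thus be restated with the mode of
convergence used in \cite{GW2}.

\begin{corollary}
Under the assumptions of Theorem~\ref{main}, for almost every $a$, the
flow $u^B+v^a$ converges to the Burgers vortex with all spatial
derivatives, uniformly in $x_h\in\R^2$ and uniformly on compact sets
in $x_3$.
\end{corollary}

Behind Theorem~\ref{main} is a quantitative estimate which holds uniformly
in time. Let $\rho$ be the standard Gaussian density on $\R$, and let $w$
be the convolution of the axial vorticity $\Omega_3=(\curl u)_3$ with
$\rho$ in the variable $x_3$. We measure the distance from $w$ to the
translates of the Burgers profile by
\begin{equation}\label{deltadef}
 \delta(x_3,t)=\inf_{Z\in\R^2}\,|w(\cdot,x_3,t)-\alpha G(\cdot-Z)|_2 .
\end{equation}

\begin{theorem}\label{quant}
Under the assumptions of Theorem~\ref{main},
\[
 \int_0^\infty\Bigl(\av{\delta^2}+\|\partial_3v\|^2+\|\nabla v_3\|^2
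 +\|v_3\|^2\Bigr)\dd t\le\|v_0\|^2 .
\]
\end{theorem}

\begin{remark}
The constant $\alpha_*$ does not depend on the size of the data, on the
period, or on the strain rate. We have not computed it. We do not know
whether the null set of labels left out in Theorem~\ref{main} can be
nonempty, and we give no rate in \eqref{conv}. Large Reynolds numbers and
asymmetric strains are not covered.
\end{remark}

Let us explain the idea of the proof. Since $|\nabla W|$ decays only like
$|x_h|^{-2}$, and Hardy's inequality fails in the plane, the term $\Pi(v)$
in \eqref{energy} is not bounded by the dissipation. The dangerous
perturbations are nearly uniform horizontal streams whose direction turns
slowly with $\log|x_h|$. Such a stream hardly deforms the vortex, but it
{\em displaces} it, by an amount that depends on the scale of observation.
Now \eqref{Wdef} represents the vortex as a superposition of Gaussian
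layers of radius $\sqrt\theta$. We let each layer choose its own center
at each height, namely a maximum point of the vorticity smoothed at that
scale, and we subtract the resulting gain from the energy. The corrected
energy is still nonnegative. Moreover, transport by a uniform stream has
no effect at a maximum point, so the nonlinear terms now depend only on
velocity differences. Their sum over all scales is bounded by
$C|\alpha|$ times the dissipation, whatever the size of the solution.

Optimizing over translations is a classical device in stability theory,
and nonquadratic Lyapunov functionals have been used to go beyond the
energy method for shear flows \cite{GC,DCG}. What appears to be new is the
independent choice of a center at every scale. The Gaussian average along
a moving plane, which turns the equation for $\Omega_3$ into a
two-dimensional one, goes back to the formula for the limiting circulation
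in \cite{GW2}.

\medskip
The Lyapunov functional is constructed in Section~\ref{lyap}, which
contains the proof of Theorem~\ref{quant} and is the only place where the
smallness of $\alpha$ matters. In Section~\ref{aver} we deduce that $v$
tends to zero in a time-averaged sense near almost every plane. In
Section~\ref{reg} we upgrade this to \eqref{conv}. Some elementary
estimates and the existence of weak solutions are deferred to
Section~\ref{app}.

\section{A Lyapunov functional}\label{lyap}

The reflection $x_2\mapsto-x_2$ changes the sign of $\alpha$, so we assume
that $\alpha>0$. (If $\alpha=0$, take $X_\theta=0$ below.
Proposition~\ref{mono} then reduces to \eqref{energy}, and
Sections~\ref{aver} and \ref{reg} apply unchanged.) The symbol $\lesssim$
hides an absolute constant; in this section it is independent of
$\alpha$, $\ell$ and $t$. We write $z$ for $x_3$, and $x$ for $x_h$ in
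integrals over $\R^2$. Convolutions in $x_h$ and in $z$ are denoted by $*$
and $\star$. For $Z\in\R^2$ we put $G^Z=G(\cdot-Z)$ and
$W^Z=W(\cdot-Z)$. Finally $\omega=\curl v$, so that
$\Omega_3=\alpha G+\omega_3$.

\subsection{Definition and positivity}

Let $\rho_\tau(z)=(4\pi\tau)^{-1/2}e^{-z^2/4\tau}$, so that
$\rho=\rho_{1/2}$. For $\theta\ge1$ we set
\[
 \tau=\tau(\theta)=\tfrac12\theta^{1/4},\qquad
 \bar v_\theta=\rho_\tau\star v_h,\qquad
 w_\theta=\rho_\tau\star\Omega_3,\qquad f_\theta=G_\theta*w_\theta .
\]
Thus $w_1=w$ and $f_\theta=\alpha G_{\theta+1}+G_\theta*\curl\bar
v_\theta$. For any $b\in L^2(\R^2)^2$, the Cauchy-Schwarz inequality and a
density argument give
\begin{equation}\label{heat}
 \theta|G_\theta*\curl b|_\infty+\theta^{3/2}|\nabla G_\theta*\curl b
 |_\infty\lesssim|b|_2,\qquad
 \lim_{\theta\to\infty}\theta|G_\theta*\curl b|_\infty=0 .
\end{equation}
For each $z$ the function $f_\theta(\cdot,z)$ is continuous and vanishes
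at infinity. It takes positive values, because
$\theta'(G_{\theta'}*f_\theta)(0,z)\to\alpha/4\pi$ as $\theta'\to\infty$.
Let $X_\theta(z)$ be its first maximum point in lexicographic order; this
choice is measurable in all parameters. We define
\[
 S_\theta(z)=f_\theta(X_\theta(z),z)-f_\theta(0,z)\ge0,\qquad
 \cM=\int_1^\infty\av{S_\theta}\dd\theta,\qquad
 \cH=\frac12\|v\|^2-\alpha\cM .
\]
By \eqref{heat} and Lemma~\ref{offset},
\begin{equation}\label{XL2}
 \alpha\min\bigl(1,|X_\theta(z)|/\sqrt\theta\bigr)\lesssim
 |\bar v_\theta(z)|_2 .
\end{equation}
Hence $\min(1,|X_\theta|)$ is square integrable in $z$. This ensures that
$\av{S_\theta}$, and similar averages of differences between the values at
$X_\theta$ and at $0$, converge absolutely also when $I=\R$.

\begin{lemma}\label{pos}
We have $0\le\cH\le\frac12\|v\|^2$.
\end{lemma}

\proof Fix $\Theta>1$. Since $\rho_\tau$ is even,
$\int_1^\Theta\av{S_\theta}\dd\theta=\av{\int\psi\,\Omega_3\dd x}$, where
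\[
 \psi(x,z)=\int_1^\Theta\!\!\int_\R\rho_\tau(z-z')\bigl(G_\theta(x-
 X_\theta(z'))-G_\theta(x)\bigr)\dd z'\dd\theta .
\]
The horizontal Fourier transform of $\psi$ is
$|k|^{-2}e^{-|k|^2}(m(k,z)-1)$, with
\[
 m(k,z)=e^{-(\Theta-1)|k|^2}+\int_1^\Theta\!\!\int_\R|k|^2
 e^{-(\theta-1)|k|^2}\rho_\tau(z-z')\,e^{-ik\cdot X_\theta(z')}
 \dd z'\dd\theta .
\]
This is an average of numbers of modulus one. Thus $|m|\le1$, which
implies $\Re(m-1)\le-\frac12|m-1|^2$. With $\gamma=\alpha e^{-|k|^2}$ we
have $\hat\Omega_3=\gamma+\hat\omega_3$, and
\[
 \Re\bigl[\gamma(\bar m-1)(\gamma+\hat\omega_3)\bigr]
 \le-\tfrac12\gamma^2|m-1|^2+\gamma|m-1||\hat\omega_3|
 \le\tfrac12|\hat\omega_3|^2\le\tfrac12|k|^2|\hat v_h|^2 .
\]
By Plancherel's theorem $\alpha\int\psi\,\Omega_3\dd x\le\frac12|v_h|_2^2$
for almost every $z$. We average in $z$ and let $\Theta\to\infty$. \QED

Next we identify the dissipation associated with $\cH$. Let $Y=X_1$. Since
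$|w-\alpha G^Z|_2^2=|w|_2^2+\alpha^2|G|_2^2-2\alpha f_1(Z)$, the infimum
in \eqref{deltadef} is attained at $Z=Y$, and
\begin{equation}\label{deltaS}
 \delta=|w-\alpha G^Y|_2,\qquad |w-\alpha G|_2^2=\delta^2+2\alpha S_1 .
\end{equation}
We introduce the axial variance
$\cV=\rho\star|\omega_3|_2^2-|\rho\star\omega_3|_2^2\ge0$ and
\[
 \cE=\av{\delta^2+\cV}+\|\partial_3v\|^2+\|\nabla v_3\|^2+\tfrac32\|v_3\|^2 .
\]
We have $|\nabla_hv_h|_2^2=|\omega_3|_2^2+|\partial_3v_3|_2^2$ and
$\|\omega_3\|^2=\av{\cV}+\|w-\alpha G\|^2$. Therefore
\begin{equation}\label{Eid}
 \cE=\|\nabla v\|^2+\tfrac32\|v_3\|^2-2\alpha\av{S_1}.
\end{equation}

\subsection{Evolution of the smoothed vorticity}

The axial vorticity satisfies
\[
 \partial_t\Omega_3+z\partial_3\Omega_3=\Delta\Omega_3+\tfrac12x_h\cdot
 \nabla_h\Omega_3+\Omega_3-\div_hF,\qquad
 F=(\alpha W+v_h)\Omega_3-v_3\omega_h .
\]
We convolve this equation with $G_\theta$ and $\rho_\tau$. Using
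$x_hG_\theta=-2\theta\nabla G_\theta$, $z\rho_\tau=-2\tau\rho_\tau'$ and
$\partial_\theta f_\theta=\Delta_hf_\theta+\tau'\partial_3^2f_\theta$, we
find
\[
 \partial_tf_\theta+z\partial_3f_\theta=(1+\theta)\partial_\theta f_\theta
 +\tfrac12x_h\cdot\nabla_hf_\theta+f_\theta-\kappa\,\partial_3^2f_\theta
 +n_\theta,
\]
where $\kappa=(1+\theta)\tau'+2\tau-1\ge0$ and
\[
 n_\theta(X,z)=\int\nabla G_\theta(x-X)\cdot(\rho_\tau\star F)(x,z)\dd x .
\]
Consequently, along any curve $1+\theta(t)=(1+\theta_0)e^{-t}$ and as long
as $\theta(t)\ge1$,
\begin{equation}\label{char}
 \frac{\rm d}{{\rm d}t}\Bigl[(1+\theta)f_\theta\bigl(\sqrt{1+\theta}\,X,
 ae^t,t\bigr)\Bigr]=(1+\theta)\bigl(n_\theta-\kappa\,\partial_3^2f_\theta
 \bigr)\bigl(\sqrt{1+\theta}\,X,ae^t,t\bigr).
\end{equation}
This identity only requires testing \eqref{veq} with rapidly decreasing
divergence-free fields, so it holds for weak solutions. For each $a$ the
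right-hand side, as a function of $X$, is locally integrable in time with
values in $C_0(\R^2)$. The same computation applies if $\tau(\theta)$ is
replaced by the constant $1/2$, in which case $\kappa=0$. This variant is
used in Section~\ref{aver}.

The central estimate of the paper concerns
$\cN_\theta(z)=n_\theta(X_\theta(z),z)-n_\theta(0,z)$.

\begin{proposition}\label{key}
There is an absolute constant $C_0$ such that, for all $\alpha>0$ and all
divergence-free $v$ with $\|v\|+\|\nabla v\|<\infty$,
\begin{equation}\label{keyest}
 \Bigl|\int_1^\infty\av{\cN_\theta}\dd\theta+\Pi(v)\Bigr|\le C_0\,\cE .
\end{equation}
Moreover $\av{|\cN_\theta|}\lesssim\|v\|^2+\|\nabla v\|^2$ for all
$\theta\ge1$, and $\int_1^\infty|\av{\cN_\theta}|\dd\theta\lesssim
\|v\|^2+\cE$.
\end{proposition}

\proof Let $h_\theta=GG_\theta/(1+\theta)$, so that
$G\nabla G_\theta=\nabla h_\theta$ and
$|h_\theta|_2+|\nabla h_\theta|_2\lesssim\theta^{-2}$. Let $g_\theta$ be
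the gradient part of $\bar v_\theta(\cdot,z)$ in the Helmholtz
decomposition of $L^2(\R^2)^2$. Since $\div_hv_h=-\partial_3v_3$, we may
define
\[
 \Lambda_\theta(Z,z)=\alpha\int\nabla h_\theta(x-Z)\cdot g_\theta\dd x
 =\alpha\int h_\theta(x-Z)\,(\rho_\tau'\star v_3)(x,z)\dd x .
\]

\medskip\noindent{\em Step 1: the value at the origin.} As
$W\cdot\nabla G_\theta=0$, we have
$n_\theta(0,z)=\Lambda_\theta(0,z)+Q_\theta(z)$, where
\[
 Q_\theta=\int\nabla G_\theta\cdot\rho_\tau\star(v_h\omega_3-v_3\omega_h)
 \dd x,\qquad\av{|Q_\theta|}\lesssim\|v\|\|\nabla v\| .
\]
Now $\div_h(v_h\omega_3-v_3\omega_h)=\curl\bigl(\div_h(v_h\otimes v_h)+
\partial_3(v_3v_h)\bigr)$, and the axial derivative has zero average. Hence
\begin{equation}\label{Qest}
 \av{Q_\theta}=-\Av{\int(v_h\otimes v_h):\nabla\nabla^\perp G_\theta\dd x},
 \qquad|\av{Q_\theta}|\lesssim\frac{\|v\|^2}{\theta^2},\qquad
 \int_1^\infty\av{Q_\theta}\dd\theta=\Pi(v),
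\end{equation}
where the last identity follows from \eqref{Wdef}.

\medskip\noindent{\em Step 2: decomposition at the maximum point.} Fix
$\theta$ and $z$, and write $X=X_\theta(z)$, $Y=Y(z)$. We decompose
\[
 w_\theta=\alpha G^Y+\zeta_\theta,\qquad
 \alpha W+\bar v_\theta=\alpha W^Y+\beta_\theta+g_\theta,\qquad
 \rho_\tau\star F=(\alpha W+\bar v_\theta)w_\theta+F_\theta .
\]
Here $\beta_\theta\in H^1(\R^2)^2$ is divergence-free and
$\curl\beta_\theta=\zeta_\theta$. We measure $\zeta_\theta$ by
$d=d_\theta(\zeta_\theta)$, where
\begin{equation}\label{ddef}
 d_\theta(\xi)^2=\int_{\R^2}\min\Bigl(\sqrt\theta|k|,\frac1{\sqrt\theta|k|}
 \Bigr)|\hat\xi(k)|^2\dd k .
\end{equation}
The weight in \eqref{ddef} has integral at most $4$ with respect to
${\rm d}\theta/\theta$. Moreover $\zeta_\theta=\zeta_1+(w_\theta-w)$ with
$|\zeta_1|_2=\delta$, and
$d_\theta(w_\theta-w)^2\lesssim\theta^{-1/2}|\bar v_\theta-\bar v_1|_2
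|w_\theta-w|_2$. Lemma~\ref{axial} therefore gives
\begin{equation}\label{dsum}
 \int_1^\infty\av{d^2}\,\frac{{\rm d}\theta}\theta\lesssim\av{\delta^2}+
 \int_1^\infty\frac{\tau\,\cE}{\theta^{3/2}}\dd\theta\lesssim\cE,\qquad
 \|\zeta_\theta\|^2\lesssim\tau\cE .
\end{equation}
Since $X$ maximizes $\alpha G_{\theta+1}(\cdot-Y)+G_\theta*\zeta_\theta$,
Lemmas~\ref{offset} and \ref{dnorm} show that
\begin{equation}\label{mu}
 \alpha\mu\lesssim\sqrt\theta\,d,\qquad\hbox{where}\quad
 \mu=\min\bigl(1,|X-Y|/\sqrt\theta\bigr).
\end{equation}

At the maximum point we have
$\int\nabla G_\theta(x-X)w_\theta\dd x=-\nabla_hf_\theta(X)=0$. We may thus
replace $\beta_\theta$ by $\beta=\beta_\theta-c$ in $n_\theta(X,z)$, for
any constant vector $c$. We choose $c$ as in Lemma~\ref{dnorm}, so that
\begin{equation}\label{betaest}
 |\chi\beta|_4\lesssim\theta^{1/4}d,\qquad\chi(x)=e^{-|x-X|^2/32\theta}.
\end{equation}
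The field $W^YG^Y$ is divergence-free and does not contribute. We are left
with
\[
 n_\theta(X,z)=J_1(X)+J_2+J_3(X)+J_4,
\]
where
\begin{align*}
 J_1(Z)&=\alpha\int\nabla G_\theta(x-Z)\cdot(W^Y\zeta_\theta+G^Y\beta)\dd x,
 &J_2&=\int\nabla G_\theta(x-X)\cdot\beta\,\zeta_\theta\dd x,\\
 J_3(Z)&=\alpha\int\nabla G_\theta(x-Z)\cdot g_\theta\,G^Y\dd x,
 &J_4&=\int\nabla G_\theta(x-X)\cdot(g_\theta\zeta_\theta+F_\theta)\dd x .
\end{align*}

\medskip\noindent{\em Step 3: the divergence-free terms.} For planar
divergence-free fields $b,b'$,
\begin{equation}\label{stress}
 \int\nabla\varphi\cdot(b\curl b'+b'\curl b)\dd x
 =-\int(b\otimes b'+b'\otimes b):\nabla\nabla^\perp\varphi\dd x .
\end{equation}
Since $|\nabla^2G_\theta(x-X)|\lesssim\theta^{-2}\chi^4$, it follows from
\eqref{betaest} that
\[
 |J_2|\lesssim\theta^{-2}|\chi\beta|_4^2\,|\chi^2|_2\lesssim d^2/\theta .
\]
Next, $J_1(Y)=0$. Indeed $W^Y$ is orthogonal to $\nabla G_\theta(x-Y)$, and
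$G^Y\nabla G_\theta(x-Y)$ is a gradient. If $|X-Y|\le\sqrt\theta$, we apply
\eqref{stress} to $J_1(X)-J_1(Y)$ and use the bound
\[
 |\nabla^2G_\theta(x-X)-\nabla^2G_\theta(x-Y)|\lesssim\mu\,\theta^{-2}\chi^4 .
\]
Otherwise $\mu=1$, and we apply \eqref{stress} to $J_1(X)$ directly. As
$|W^Y(x)|\lesssim|x-Y|^{-1}$, we have $|\chi W^Y|_{4/3}\lesssim\theta^{1/4}$.
In both cases we obtain, by \eqref{mu} and \eqref{betaest},
\[
 |J_1(X)|\lesssim\alpha\mu\,\theta^{-2}|\chi\beta|_4\,|\chi W^Y|_{4/3}
 \lesssim\alpha\mu\,\theta^{-3/2}d\lesssim d^2/\theta .
\]

\medskip\noindent{\em Step 4: the three-dimensional terms.} We have
$|\nabla G_\theta|_4\lesssim\theta^{-5/4}$ and
$|\nabla G_\theta|_\infty\lesssim\theta^{-3/2}$. By Lemma~\ref{axial} and
\eqref{dsum},
\[
 \av{|J_4|}\lesssim\bigl(\theta^{-5/4}\tau^{1/2}+\theta^{-3/2}\tau\bigr)\cE
 \lesssim\theta^{-9/8}\cE .
\]
Furthermore $J_3(Y)=\Lambda_\theta(Y,z)$, and \eqref{mu} gives
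\[
 |J_3(X)-J_3(Y)|\lesssim\alpha\mu\,\theta^{-3/2}|g_\theta|_8
 \lesssim\theta^{-1}\bigl(d^2+|g_\theta|_8^2\bigr).
\]
By Lemma~\ref{axial}, $\av{|g_\theta|_8^2}\lesssim\tau^{-1/2}\cE\lesssim
\theta^{-1/8}\cE$. (This gain is the reason for letting $\tau$ grow with
$\theta$.) Altogether we have shown that
\begin{equation}\label{errest}
 \av{|n_\theta(X_\theta(z),z)-\Lambda_\theta(Y(z),z)|}\lesssim
 \theta^{-1}\av{d^2}+\theta^{-9/8}\cE .
\end{equation}

\medskip\noindent{\em Step 5: the linear term.} Write
$h^Z=h_\theta(\cdot-Z)$. For all $Z,Z'\in\R^2$,
\begin{equation}\label{hdiff}
 \alpha|h^Z-h^{Z'}|_2\lesssim\theta^{-2}\alpha\min(1,|Z-Z'|)\lesssim
 \theta^{-2}|\alpha G^Z-\alpha G^{Z'}|_2 .
\end{equation}
Since $|\alpha G^Y-\alpha G|_2\le2|w-\alpha G|_2$, the function
$R_\theta(z)=\Lambda_\theta(Y(z),z)-\Lambda_\theta(0,z)$ satisfies
$\av{|R_\theta|}\lesssim\|\omega_3\|\|v_3\|$. By Fubini's theorem and
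translation invariance,
\[
 \av{R_\theta}=\alpha\int_\R\rho_\tau'(\eta)\Av{\int\bigl(h^{Y(z+\eta)}-h^0
 \bigr)v_3(x,z)\dd x}\dd\eta .
\]
As $\int\rho_\tau'=0$, we may replace $h^0$ by $h^{Y(z)}$ in this formula.
We then use \eqref{hdiff} together with
\[
 |\alpha G^{Y(z+\eta)}-\alpha G^{Y(z)}|_2\le\delta(z+\eta)+\delta(z)+
 |w(z+\eta)-w(z)|_2 .
\]
By Lemma~\ref{axial} we get
\begin{equation}\label{Rest}
 |\av{R_\theta}|\lesssim\theta^{-2}\cE\int_\R|\rho_\tau'(\eta)|(1+|\eta|)
 \dd\eta\lesssim\theta^{-2}\cE .
\end{equation}

Finally $\cN_\theta=[n_\theta(X_\theta,z)-\Lambda_\theta(Y,z)]+R_\theta-
Q_\theta$. All assertions now follow from \eqref{Qest}, \eqref{dsum},
\eqref{errest} and \eqref{Rest}, since $d\lesssim|\zeta_\theta|_2$ and
$\cE\le\|\nabla v\|^2+\frac32\|v\|^2$. \QED

\subsection{Decay of the functional}

\begin{proposition}\label{mono}
For any $\alpha>0$, any suitable weak solution and any $T>0$,
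\[
 \cH(T)+(1-C_0\alpha)\int_0^T\cE(t)\dd t\le\cH(0).
\]
\end{proposition}

\proof Let $\tilde f_\theta(X,z)=f_\theta(X,z)-f_\theta(0,z)$, so that
$S_\theta=\max_X\tilde f_\theta$. We first claim that
\begin{equation}\label{concave}
 \av{(\partial_3^2\tilde f_\theta)(X_\theta(z),z)}\le0 .
\end{equation}
Indeed $S_\theta(z\pm\eta)\ge\tilde f_\theta(X_\theta(z),z\pm\eta)$, with
equality when $\eta=0$. Hence, for $\eta>0$,
\[
 S_\theta(z+\eta)+S_\theta(z-\eta)-2S_\theta(z)\ge\int_{-\eta}^\eta
 (\eta-|\eta'|)\,(\partial_3^2\tilde f_\theta)(X_\theta(z),z+\eta')\dd\eta'.
\]
The left-hand side has zero average in $z$. On the right,
$|\partial_3^2\tilde f_\theta|$ is bounded by $\min(1,|X_\theta(z)|)$ times
the $W^{1,\infty}(\R^2)$ norm of $\partial_3^2f_\theta(\cdot,z+\eta')$, and
both factors are square integrable in $z$. We average, divide by $\eta^2$
and let $\eta\to0$. This proves \eqref{concave}.

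Now fix a label $a$ and a curve $\theta(t)$ as in \eqref{char}. The bracket
in \eqref{char} is absolutely continuous and almost everywhere
differentiable in time, with values in $C_0(\R^2)$. Its maximum over $X$
is therefore absolutely continuous. At almost every time, the derivative of
the maximum equals the time derivative evaluated at any maximum point.
Subtracting the value at $X=0$, we obtain
\[
 \frac{\rm d}{{\rm d}t}\bigl[(1+\theta)S_\theta(ae^t,t)\bigr]=(1+\theta)
 \bigl[\cN_\theta-\kappa\,(\partial_3^2\tilde f_\theta)(X_\theta,\cdot)
 \bigr](ae^t,t).
\]
The right-hand side is integrable in $(a,t)$, by Proposition~\ref{key} and
\eqref{XL2}. Since $\kappa\ge0$, \eqref{concave} yields, in integrated
form,
\[
 \frac{\rm d}{{\rm d}t}\bigl[(1+\theta)\av{S_\theta}\bigr]\ge(1+\theta)
 \av{\cN_\theta}.
\]
We follow each curve up to time $T$, or until it reaches $\theta=1$ if this
happens earlier. We then integrate over $\theta_0\ge1$ with respect to
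${\rm d}\theta_0/(1+\theta_0)={\rm d}\theta/(1+\theta)$. The curves that
stop before time $T$ contribute $\int_0^T2\av{S_1}\dd t$. Using
\eqref{keyest}, we find
\[
 \cM(T)-\cM(0)+\int_0^T2\av{S_1}\dd t\ge\int_0^T\!\!\int_1^\infty
 \av{\cN_\theta}\dd\theta\dd t\ge-\int_0^T\bigl(\Pi(v)+C_0\cE\bigr)\dd t .
\]
We multiply by $\alpha$ and subtract the result from \eqref{energy}. The
terms containing $\Pi(v)$ cancel, and \eqref{Eid} gives the claim. \QED

We set $\alpha_*=\min(1,1/(2C_0))$. If $\alpha\le\alpha_*$,
Proposition~\ref{mono} and Lemma~\ref{pos} imply
\begin{equation}\label{Eint}
 \int_0^\infty\cE(t)\dd t\le\|v_0\|^2,
\end{equation}
which proves Theorem~\ref{quant}.

\section{Convergence of the axial averages}\label{aver}

Estimate \eqref{Eint} controls the shape of the vortex but not its
position, since $\cE$ vanishes on all translates of the Burgers profile.
We now show that the vortex returns to the axis, and that no large-scale
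stream survives. From here on we use only \eqref{Eint} and
$0\le\alpha\le1$.

With the notation of Section~\ref{lyap} for $\theta=1$, let
\begin{align*}
 \sigma(z,t)&=\delta^2+\cV+|\partial_3v|_2^2+|\nabla v_3|_2^2+|v_3|_2^2
 +|g_1|_4^2+|F_1|_1,\\
 \bar\sigma(a,t)&=\sigma(ae^t,t)+\int_\R\frac{\sigma(ae^t+z,t)}
 {(1+|z|)^{3/2}}\dd z .
\end{align*}
By Lemma~\ref{axial} we have $\int_I\bar\sigma\dd a\lesssim\av\sigma
\lesssim\cE$. Thus \eqref{Eint} implies that
\begin{equation}\label{good}
 \int_0^\infty\bar\sigma(a,t)\dd t<\infty
\end{equation}
for almost every $a\in I$. We fix such a label for the rest of the proof
and write $\bar\sigma(t)=\bar\sigma(a,t)$. Let $w^a(t)=w(\cdot,ae^t,t)$ and
\[
 P_\theta(X,t)=(1+\theta)\bigl(G_\theta*w^a(t)\bigr)\bigl(\sqrt{1+\theta}\,X
 \bigr),\qquad K(t)=\sup_{\theta\ge1}|P_\theta(\cdot,t)|_\infty .
\]
For the Burgers vortex itself, $P_\theta=\alpha G$ for all $\theta$.

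\begin{proposition}\label{center}
The function $K$ is bounded on $[0,\infty)$, and
$|w^a(t)-\alpha G|_2^2\le\bar\sigma(t)+o(1)$ as $t\to\infty$.
\end{proposition}

\proof By \eqref{heat}, $K$ is bounded on bounded time intervals. On the
plane $z=ae^t$ we have, as in Step~2 above,
\[
 \rho\star F=\alpha^2W^YG^Y+F',\qquad
 F'=\alpha W^Y\zeta_1+(\beta_1+g_1)w^a+F_1,
\]
and $W^YG^Y$ is divergence-free. Since
$\theta|G_\theta*\zeta_1|_\infty\le1+K$ for $\theta\ge1$,
Lemma~\ref{hedberg} gives
\[
 |\beta_1|_{L^2+L^4}\lesssim\delta+(1+K)^{1/2}\delta^{1/2}.
\]
Using also $W\in L^4(\R^2)$ and $|w^a|_2\lesssim1+\delta$, we get
\[
 |F'|_{L^1+L^{4/3}}\lesssim(1+K)^{1/2}(\bar\sigma^{1/4}+\bar\sigma).
\]
We apply \eqref{char} with $\tau\equiv1/2$ and $\kappa=0$, along the curve
$1+\theta(s)=(1+\theta)e^{t-s}$, $0\le s\le t$. For $\theta'\ge1$ we have
$(1+\theta')|\div G_{\theta'}*F'|_\infty\lesssim\theta'^{-1/4}
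|F'|_{L^1+L^{4/3}}$, and $\theta(s)\ge e^{t-s}$. Hence, for all
$\theta\ge1$,
\begin{equation}\label{duh}
 |P_\theta(\cdot,t)-P_{\theta(0)}(\cdot,0)|_\infty\lesssim
 \Bigl(1+\sup_{s\le t}K(s)\Bigr)^{1/2}\int_0^te^{-(t-s)/4}
 (\bar\sigma^{1/4}+\bar\sigma)(s)\dd s .
\end{equation}
By \eqref{good} and H\"older's inequality, the last integral is bounded and
tends to zero as $t\to\infty$. The right-hand side of \eqref{duh} is
sublinear in $K$, so $K$ is bounded.

Now take $\theta=1$ in \eqref{duh}. By \eqref{heat},
$P_{\theta(0)}(\cdot,0)\to\alpha G$ uniformly as $t\to\infty$. Thus
$G*w^a(t)\to\alpha G_2$ uniformly. The limit is maximal at the origin, so
$S_1(ae^t,t)\to0$, and we conclude by \eqref{deltaS}. \QED

We translate this into bounds on the velocity itself. Let $B_R(x)$ denote
a ball of $\R^3$, and set
\begin{align*}
 A(t)^2&=\sup_{R\ge1}\ \sup_{y_h\in\R^2}\ \frac1{R^{7/2}}
 \int_{B_R(y_h,ae^t)}|v(x,t)|^2\dd x,\\
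 D(t)^2&=\sup_{R\ge1}\ \frac1{R^{3/2}}\int_{|z-ae^t|\le R}
 \bigl(|\nabla v|_2^2+|v_3|_2^2\bigr)\dd z .
\end{align*}

\begin{corollary}\label{AD}
As $t\to\infty$, $\ \int_{t-2}^t\bigl(A(s)^2+D(s)^2\bigr)\dd s\to0$.
\end{corollary}

\proof Apart from $|\omega_3|_2^2$, all terms in
$|\nabla v|_2^2+|v_3|_2^2$ are bounded by $C\sigma$ and contribute at most
$C\bar\sigma$ to $D^2$. For the remaining term we use the identity
\[
 \rho\star|\omega_3|_2^2=\cV+|w-\alpha G|_2^2
\]
in two ways. At $z=ae^t$, Proposition~\ref{center} gives
$\int_{|z-ae^t|\le R}|\omega_3|_2^2\dd z\le C_R(\bar\sigma+o(1))$ for each
fixed $R$. For arbitrary $z$ the right-hand side of the identity is at most
$C(\sigma+1)$, so the same integral is at most $C(R^{3/2}\bar\sigma+R)$.
Thus $D^2\le C_{R_0}(\bar\sigma+o(1))+CR_0^{-1/2}$ for every $R_0\ge1$,
which proves the claim for $D$.

Let $\bar v=(\rho\star v)(\cdot,ae^t,t)$ and $\xi=w^a-\alpha G$. The
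horizontal part of $\bar v$ is the sum of $g_1$ and of a divergence-free
field with vorticity $\xi$, and $|\bar v_3|_2^2\lesssim\bar\sigma$. By
Lemma~\ref{hedberg},
\[
 |\bar v|_{L^2+L^4}^2\lesssim\bar\sigma+|\xi|_2^2+(1+K)|\xi|_2 .
\]
The integral of $|\bar v|^2$ over a ball of radius $R\ge1$ is at most
$CR^2$ times this quantity. On the other hand, the inequality
$|v(z)-v(z')|_2^2\le|z-z'|\,\bigl|\int_{z'}^z|\partial_3v|_2^2\bigr|$
implies that $|v(z)-\bar v|_2^2\lesssim(1+|z-ae^t|)^{5/2}\bar\sigma$.
Therefore $A^2\lesssim\bar\sigma+|\xi|_2^2+(1+K)|\xi|_2$, and the claim for
$A$ follows from Proposition~\ref{center}. \QED

\section{Eventual regularity and uniform convergence}\label{reg}

The solution may still be large, or singular, far from the plane
$x_3=ae^t$, and those regions act on that plane through the pressure. The
quantities $A$ and $D$ are designed to control this influence. Norms of
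this type, and the splitting of the pressure that we use, are standard in
the theory of nondecaying weak solutions; see for instance \cite{BKT}.

Let $R\ge1$, and let $B_R$, $B_{2R},\dots$ be concentric balls whose center
lies on the plane $x_3=ae^t$. By the Gagliardo-Nirenberg inequality,
\begin{equation}\label{L3}
 \|v\|_{L^3(B_{4R})}^3\lesssim R^{15/4}\bigl((AD)^{3/2}+A^3\bigr)\lesssim
 R^{15/4}A\,(A^2+D^2).
\end{equation}

\begin{lemma}\label{plem}
On $B_{2R}$ we can write $p=c(t)+p'+p''$, where
\[
 \|p'\|_{L^{3/2}(B_{2R})}\lesssim\|v\|_{L^3(B_{4R})}^2,\qquad
 \|p''\|_{L^2(B_{2R})}\lesssim R^{11/4}(A+A^2+D).
\]
\end{lemma}

\proof In \eqref{press} we split $T$ and $v_3$ into their restrictions to
$B_{4R}$ and to its complement. The inner part of $v\otimes v$ produces
$p'$, which is estimated by the Calder\'on-Zygmund theorem. The other inner
terms produce a function whose $L^2(B_{2R})$ norm is at most
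$CR\|v\|_{L^2(B_{4R})}\lesssim R^{11/4}A$. The outer terms produce a
function whose gradient is bounded on $B_{2R}$ by a constant times
\[
 \sum_{R'=2^jR}\Bigl(\frac1{R'^4}\int_{B_{R'}}(|v|^2+|v|)\dd x+\frac1{R'^3}
 \int_{B_{R'}}|v_3|\dd x\Bigr)\lesssim R^{-1/2}A^2+R^{-3/4}(A+D),
\]
where the sum is over $j\ge0$. After subtracting a constant, this function
has $L^2(B_{2R})$ norm at most $CR^2(A^2+A+D)$. \QED

\begin{proposition}\label{Asup}
$A(t)\to0$ as $t\to\infty$.
\end{proposition}

\proof Since $u^B$ is a smooth solution of \eqref{NS}, the local energy
inequality for $u$ is equivalent to the corresponding inequality for $v$.
For almost every $t_1$, all $t>t_1$ and all smooth $\varphi\ge0$ with
compact support, it gives
\begin{align*}
 \int|v|^2\varphi\dd x\,\Big|_{t_1}^t\le\int_{t_1}^t\!\int\Bigl(&|v|^2
 \bigl(\partial_t\varphi+\Delta\varphi+(u^B+v)\cdot\nabla\varphi\bigr)\\
 &+2p\,v\cdot\nabla\varphi-2\varphi\,v\cdot(v\cdot\nabla)u^B\Bigr)\dd x\dd s .
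\end{align*}
We take $\varphi=\varphi_0((x-y(s))/R)$, where $\varphi_0$ equals one on
$B_1(0)$ and is supported in $B_2(0)$, and $y(s)=(e^{-s/2}y_h,ae^s)$. As
$\dot y=My$, the function $\partial_t\varphi+u^B\cdot\nabla\varphi$ is
bounded uniformly in $y_h$ and $R\ge1$. So is $\nabla u^B$. By \eqref{L3}
and Lemma~\ref{plem}, the space integral on the right is at most
$CR^{7/2}(1+A)(A^2+D^2)$. Taking the supremum over $y_h$ and $R$, we get
\[
 A(t)^2\lesssim A(t_1)^2+\int_{t_1}^t(1+A)(A^2+D^2)\dd s .
\]
Given $t_0\ge2$, let $\varepsilon=\int_{t_0-2}^{t_0}(A^2+D^2)\dd s$, and
choose an admissible $t_1\in(t_0-2,t_0-1)$ with $A(t_1)^2\le\varepsilon$.
The number $A_*=\sup_{[t_1,t_0]}A$ is finite by Definition~\ref{suit}, and
it satisfies $A_*^2\lesssim(1+A_*)\varepsilon$. Hence
$A(t_0)^2\lesssim\varepsilon+\varepsilon^2$, which tends to zero as
$t_0\to\infty$ by Corollary~\ref{AD}. \QED

We now invoke the regularity criterion of Caffarelli, Kohn and Nirenberg
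\cite{CKN}, in the form given in \cite[Lemma~2.2]{ESS}. Let
$Q_r=B_r(0)\times(t_0-r^2,t_0)$. There are absolute constants
$\varepsilon_0>0$ and $c_k$ such that, if $(u,P)$ is a suitable weak
solution of \eqref{NS} in $Q_r$ and
\begin{equation}\label{CKN}
 \frac1{r^2}\int_{Q_r}\bigl(|u|^3+|P|^{3/2}\bigr)\dd x\dd t<\varepsilon_0,
\end{equation}
then for each $k\ge0$ the function $\nabla^ku$ is H\"older continuous and
bounded by $c_kr^{-1-k}$ in the closure of $Q_{r/2}$.

\medskip\noindent{\bf Proof of Theorem~\ref{main}:} Let $a$ satisfy
\eqref{good}, and let $x^0$ be any point with $|x^0_3-ae^{t_0}|\le L$. The
trajectory $y(t)=e^{(t-t_0)M}x^0$ satisfies $|y_3(t)-ae^t|\le L$ for
$t\le t_0$. In the accelerated frame centered at $y(t)$, the flow becomes
\begin{align*}
 \tilde u(x,t)&=Mx+(\alpha W+v)(y(t)+x,t),\\
 \tilde P(x,t)&=-\tfrac12|Mx|^2+(\alpha^2p^W+p)(y(t)+x,t)-c(t),
\end{align*}
which is again a suitable weak solution of \eqref{NS}. The terms that do
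not involve $v$ or $p-c$ are bounded on $Q_1$, so their contribution to
\eqref{CKN} is at most $Cr^3$. We fix $r\in(0,1]$ such that it is smaller
than $\varepsilon_0/2$.

To bound the other terms we apply \eqref{L3} and Lemma~\ref{plem} with
$R=L+1$ and center $(y_h(t),ae^t)$. Their contribution to \eqref{CKN} is at
most
\[
 C(L)\int_{t_0-1}^{t_0}\Bigl(A\,(A^2+D^2)+(A+A^2+D)^{3/2}\Bigr)\dd t .
\]
This does not depend on $x^0$, and it tends to zero as $t_0\to\infty$ by
Corollary~\ref{AD} and Proposition~\ref{Asup}. Thus \eqref{CKN} holds for
all large $t_0$. Consequently $v(\cdot,t_0)$ is smooth in $B_{r/2}(x^0)$,
and each of its derivatives is bounded there independently of $x^0$ and
$t_0$. Since $\|v(t_0)\|_{L^2(B_{r/2}(x^0))}\le C(L)A(t_0)\to0$,
interpolation gives \eqref{conv}. \QED

\section{Appendix}\label{app}

We gather here the auxiliary estimates used above, and we recall how weak
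solutions are obtained.

\subsection{Axial averages}

\begin{lemma}\label{axial}
With the notation of Section~\ref{lyap}, for all $\theta\ge1$ and
$\eta\in\R$,
\begin{gather*}
 \|w_\theta-w\|^2+\|\bar v_\theta-\bar v_1\|^2+\av{|F_\theta|_1}\lesssim
 \tau\cE,\qquad\av{|w(z+\eta)-w(z)|_2^2}\le\eta^2\cE,\\
 \av{|g_\theta|_4^2}\lesssim\cE,\qquad\av{|g_\theta|_8^2}\lesssim
 \tau^{-1/2}\cE .
\end{gather*}
\end{lemma}

\proof We use the Fourier transform in $x_h$ and $z$ (Fourier series in $z$
in the periodic case), with dual variables $k$ and $q$. Convolution with
$\rho_\tau$ is multiplication by $e^{-\tau q^2}$, and $\av\cV$ is the
quadratic form with symbol $1-e^{-q^2}$, evaluated at $\omega_3$. For
$\tau\ge1/2$,
\begin{equation}\label{mult}
 (e^{-q^2/2}-e^{-\tau q^2})^2\le1-e^{-2\tau q^2}\le2\tau(1-e^{-q^2})\le
 2\tau q^2 .
\end{equation}
This gives the bounds on $w_\theta-w$ and $\bar v_\theta-\bar v_1$. The
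bound on $w(z+\eta)-w(z)$ follows from $q^2e^{-q^2}\le1-e^{-q^2}$. Next,
since $W$ and $G$ do not depend on $z$,
\[
 F_\theta(z)=\int_\R\rho_\tau(z-z')\bigl(v_h(z')-\bar v_\theta(z)\bigr)
 \bigl(\omega_3(z')-\rho_\tau\star\omega_3(z)\bigr)\dd z'
 -\rho_\tau\star(v_3\omega_h)(z).
\]
By the Cauchy-Schwarz inequality and \eqref{mult},
$\av{|F_\theta|_1}\le2\tau\|\partial_3v_h\|\av\cV^{1/2}+\|v_3\|\|\omega_h\|$.
Here $\|\omega_h\|\le\|\partial_3v_h\|+\|\nabla_hv_3\|$.

Finally $|\hat g_\theta|\le|\hat v_h|$, and incompressibility gives
$|k||\hat g_\theta|=|q|e^{-\tau q^2}|\hat v_3|$. Hence
$|k||\hat g_\theta|^2\le|q||\hat v_3||\hat v_h|$, and
\[
 \av{|g_\theta|_{\dot H^{1/2}}^2}\lesssim\|v_3\|\|\partial_3v_h\|,\qquad
 \av{|g_\theta|_{\dot H^1}^2}\lesssim\tau^{-1}\|v_3\|^2 .
\]
We conclude by interpolation, using the embeddings
$\dot H^{1/2}(\R^2)\hookrightarrow L^4$ and
$\dot H^{3/4}(\R^2)\hookrightarrow L^8$. \QED

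\subsection{Estimates in the plane}

\begin{lemma}\label{offset}
Let $\theta\ge1$ and $\alpha>0$. If $X$ is a maximum point of
$\alpha G_{\theta+1}(\cdot-Y)+\phi$, where $\phi\in C^1(\R^2)$, then
\[
 \alpha\min\bigl(1,|X-Y|/\sqrt\theta\bigr)\lesssim\theta|\phi|_\infty+
 \theta^{3/2}|\nabla\phi|_\infty .
\]
\end{lemma}

\proof If $|X-Y|\ge\sqrt\theta$, then $\alpha/\theta\lesssim\alpha
G_{\theta+1}(0)-\alpha G_{\theta+1}(X-Y)\le2|\phi|_\infty$. Otherwise
$\alpha|X-Y|/\theta^2\lesssim\alpha|\nabla G_{\theta+1}(X-Y)|=
|\nabla\phi(X)|$. \QED

\begin{lemma}\label{dnorm}
Let $b\in H^1(\R^2)^2$ be divergence-free, let $\xi=\curl b$, and let
$d=d_\theta(\xi)$ be defined by \eqref{ddef}. Then
\[
 \theta|G_\theta*\xi|_\infty+\theta^{3/2}|\nabla G_\theta*\xi|_\infty
 \lesssim\sqrt\theta\,d .
\]
Moreover, for each $X\in\R^2$ there is $c\in\R^2$ such that
$|e^{-|x-X|^2/32\theta}(b-c)|_4\lesssim\theta^{1/4}d$.
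\end{lemma}

\proof The first bound follows from the Cauchy-Schwarz inequality in
Fourier variables, because $|k|^{-1}$ is locally integrable in $\R^2$. For
the second, write $b=b_<+b_>$, where $b_<$ contains the frequencies
$|k|<\theta^{-1/2}$. Since $|\hat b|=|\hat\xi|/|k|$,
\[
 |b_>|_4\lesssim|b_>|_{\dot H^{1/2}}\lesssim\theta^{1/4}d,\qquad
 |\nabla b_<|_\infty\lesssim\int_{|k|<\theta^{-1/2}}|\hat\xi|\dd k\lesssim
 \theta^{-1/2}d .
\]
It suffices to take $c=b_<(X)$. \QED

The last estimate is a refined Sobolev inequality, which we prove by
Hedberg's method \cite{He}.

\begin{lemma}\label{hedberg}
Let $b\in H^1(\R^2)^2$ be divergence-free and let $\xi=\curl b$. If
$\theta|G_\theta*\xi|_\infty\le K$ for all $\theta\ge1$, then
$|b|_{L^2+L^4}\lesssim|\xi|_2+(K|\xi|_2)^{1/2}$.
\end{lemma}

\proof We have $b=-\int_0^\infty\nabla^\perp G_\theta*\xi\dd\theta$. The
integrand is bounded by $C\theta^{-1/2}\xi^*$, where $\xi^*$ is the
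Hardy-Littlewood maximal function. For $\theta\ge2$ it is also bounded by
$|\nabla G_{\theta/2}|_1|G_{\theta/2}*\xi|_\infty\lesssim K\theta^{-3/2}$.
Splitting the integral at $\theta=2+K/\xi^*(x)$, we get
$|b|\lesssim\xi^*+(K\xi^*)^{1/2}$. Since $|\xi^*|_2\lesssim|\xi|_2$, the
result follows. \QED

\subsection{Existence of suitable weak solutions}\label{exist}

The construction is that of \cite{Le,CKN}, and we only indicate how the
strain is accommodated. In \eqref{veq} one replaces $(v\cdot\nabla)v$ by
$(J_\epsilon v\cdot\nabla)v$, where $J_\epsilon$ is a mollifier. In the
coordinates $y=e^{-tM}x$ the unbounded term $Mx\cdot\nabla$ disappears and
the period becomes $\ell$. The Laplacian and the divergence then have
coefficients that are constant in space and smooth in time. The term
$\nabla\Delta^{-1}\partial_3v_3$ in \eqref{press} defines a bounded
operator on $L^2$.

The regularized problem is therefore solved by the usual fixed point
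argument, and its solution satisfies \eqref{energy} with equality. Since
$|\Pi(v)|\lesssim\|v\|^2$, this gives bounds on bounded time intervals
which do not depend on $\epsilon$. Local compactness yields a limit which
satisfies i) and ii) of Definition~\ref{suit}, and for which the local
energy inequality holds starting from $t=0$.

To obtain \eqref{energy}, one uses $e^{-t}\varphi_0(y/R)$ as a test function
in the local energy inequality, cutting off only the horizontal variables
in the periodic case, and lets $R\to\infty$. The only nonstandard flux
comes from the pressure $-3\Delta^{-1}\partial_3v_3$. This function belongs
to $L^6(\R^3)$ if $I=\R$, and to $L^2$ of a period otherwise. In both cases
the flux is bounded, locally uniformly in time, by $C\|v\|$ times the $L^2$
norm of $v$ on the support of $\nabla\varphi_0(y/R)$. Its time integral
thus tends to zero.

\begin{thebibliography}{99}

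\bibitem{BKT} Z.~Bradshaw, I.~Kukavica and T.-P.~Tsai. Existence of global
weak solutions to the Navier-Stokes equations in weighted spaces.
{\em Indiana Univ. Math. J.}, 71:191--212, 2022.

\bibitem{Bu} J.~M.~Burgers. A mathematical model illustrating the theory of
turbulence. {\em Adv. Appl. Mech.}, 1:171--199, 1948.

\bibitem{CKN} L.~Caffarelli, R.~Kohn and L.~Nirenberg. Partial regularity of
suitable weak solutions of the Navier-Stokes equations. {\em Comm. Pure
Appl. Math.}, 35:771--831, 1982.

\bibitem{DCG} D.~Darrow, E.~Carlson and D.~Goluskin. Quartic Lyapunov
functions for global fluid stability. arXiv:2606.18232, 2026.

\bibitem{ESS} L.~Escauriaza, G.~Seregin and V.~\v{S}ver\'ak.
$L_{3,\infty}$-solutions of the Navier-Stokes equations and backward
uniqueness. {\em Russian Math. Surveys}, 58:211--250, 2003.

\bibitem{GM1} Th.~Gallay and Y.~Maekawa. Three-dimensional stability of
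Burgers vortices. {\em Comm. Math. Phys.}, 302:477--511, 2011.

\bibitem{GM2} Th.~Gallay and Y.~Maekawa. Long-time asymptotics for
two-dimensional exterior flows with small circulation at infinity.
{\em Anal. PDE}, 6:973--991, 2013.

\bibitem{GM3} Th.~Gallay and Y.~Maekawa. Existence and stability of viscous
vortices. In {\em Handbook of Mathematical Analysis in Mechanics of Viscous
Fluids}, Springer, 2018. arXiv:1610.08384.

\bibitem{GW1} Th.~Gallay and C.~E.~Wayne. Global stability of vortex
solutions of the two-dimensional Navier-Stokes equation. {\em Comm. Math.
Phys.}, 255:97--129, 2005.

\bibitem{GW2} Th.~Gallay and C.~E.~Wayne. Three-dimensional stability of
Burgers vortices: the low Reynolds number case. {\em Physica D},
213:164--180, 2006.

\bibitem{GC} P.~J.~Goulart and S.~Chernyshenko. Global stability analysis of
fluid flows using sum-of-squares. {\em Physica D}, 241:692--704, 2012.

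\bibitem{He} L.~I.~Hedberg. On certain convolution inequalities. {\em Proc.
Amer. Math. Soc.}, 36:505--510, 1972.

\bibitem{KPS} G.~Karch, D.~Pilarczyk and M.~E.~Schonbek. $L^2$-asymptotic
stability of singular solutions to the Navier-Stokes system of equations in
$\R^3$. {\em J. Math. Pures Appl.}, 108:14--40, 2017.

\bibitem{LH} S.~Leibovich and Ph.~Holmes. Global stability of the Burgers
vortex. {\em Phys. Fluids}, 24:548--549, 1981.

\bibitem{Le} J.~Leray. Sur le mouvement d'un liquide visqueux emplissant
l'espace. {\em Acta Math.}, 63:193--248, 1934.

\bibitem{MMP} Y.~Maekawa, H.~Miura and C.~Prange. On stability of blow-up
solutions of the Burgers vortex type for the Navier-Stokes equations with a
linear strain. arXiv:1807.10341, 2018.

\bibitem{MKO} H.~K.~Moffatt, S.~Kida and K.~Ohkitani. Stretched
vortices---the sinews of turbulence; large-Reynolds-number asymptotics.
{\em J. Fluid Mech.}, 259:241--264, 1994.

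\bibitem{RD} M.~Rossi and S.~Le~Diz\`es. Three-dimensional temporal spectrum
of stretched vortices. {\em Phys. Rev. Lett.}, 78:2567--2569, 1997.

\bibitem{SR} P.~J.~Schmid and M.~Rossi. Three-dimensional stability of a
Burgers vortex. {\em J. Fluid Mech.}, 500:103--112, 2004.

\bibitem{To} A.~A.~Townsend. On the fine-scale structure of turbulence.
{\em Proc. R. Soc. Lond. A}, 208:534--542, 1951.

\bibitem{Vi} Q.~Vila. Stability of three-dimensional Oseen vortices under
helical perturbations. arXiv:2401.15370, 2024.

\end{thebibliography}

\end{document}
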